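\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\n}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Ric}{Ric}

\title[Rigidity of smooth black holes]{Rigidity of smooth stationary black holes without trapped rays of zero energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Alexakis, Ionescu and Klainerman: a smooth stationary vacuum black hole with a bifurcate horizon is a Kerr black hole, provided that no null geodesic orthogonal to the stationary Killing field is trapped. We show that the metric is real-analytic in the ergoregion, using complex deformations on which the stationary Einstein equations become elliptic.
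\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Settings and main results}

Let $(M,g)$ be a smooth ($C^\infty$), oriented and time-oriented Lorentzian four-manifold with $\Ric(g)=0$, and let $T$ be a Killing field with flow $\Phi_t$. Following \cite{AIK10b}, we call $(M,g,T)$ a \emph{regular stationary black hole} if there is an embedded spacelike hypersurface $\Sigma^0\simeq\{x\in\R^3:|x|>1/2\}$ with the following properties.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} For some large $R$, the orbits of $T$ through $\{|x|>R\}$ form a region $M^{\rm end}\simeq\R\times\{|x|>R\}$ in which $T=\partial_t$ and $\partial^\alpha(g-g_{\rm Mink})=O(|x|^{-1-|\alpha|})$.
\item\label{H2} The exterior $E=I^-(M^{\rm end})\cap I^+(M^{\rm end})$ is globally hyperbolic and meets $\Sigma^0$ in $\Sigma=\{|x|>1\}$. The flow of $T$ induces a diffeomorphism $\R\times\Sigma\to E$.
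\item\label{H3} Near the sphere $S_0=\{|x|=1\}$, the boundaries of $I^\pm(M^{\rm end})$ are smooth non-expanding null hypersurfaces that meet transversally along $S_0$. The field $T$ is tangent to both and does not vanish identically on $S_0$.\footnote{The last condition sets aside non-rotating horizons, which are handled by the static theory; see \cite{CC08}.}
\end{enumerate}

The rigidity conjecture asserts that $E$ is then the exterior of a Kerr black hole. This is known if $g$ is assumed to be real-analytic. Analyticity is automatic where $T$ is timelike, because the stationary equations are elliptic there. It is not automatic in the ergoregion, where $T$ is spacelike and the equations have real characteristics. These characteristics are the following curves.

\begin{definition}
A \emph{zero-energy vector} is a non-zero null vector orthogonal to $T$. A \emph{ray} is a maximal affinely parametrized geodesic of $E$ whose tangent is a zero-energy vector. A ray is \emph{trapped} if its projection to $\Sigma$ along the orbits of $T$ is contained in a compact subset of $\Sigma$.
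\end{definition}

Alexakis, Ionescu and Klainerman conjectured that the absence of trapped rays can replace analyticity; see \cite{IK15}. Our main result is that it can.

\begin{theorem}\label{thm:main}
Let $(M,g,T)$ be a regular stationary black hole without trapped rays. Then $g$ is real-analytic and axisymmetric on $E$, and $E$ is isometric to the exterior of a subextremal Kerr black hole.
\end{theorem}

No smallness is assumed. Subextremal Kerr exteriors have no trapped rays, although they have trapped null geodesics of non-zero energy \cite{IK09,IK15}. Hence Theorem \ref{thm:main} characterizes them among regular stationary black holes.

The analytic input is a local statement. We say that $g$ is \emph{analytic} at a point if its coefficients are real-analytic in some smooth chart around that point.

\begin{theorem}\label{thm:local}
Let $g$ be a smooth Lorentzian vacuum metric near a point $x_0$ of a four-manifold, and $T$ a Killing field with $T(x_0)\neq0$. Let $\psi$ be a smooth function such that $T\psi=0$, $\psi(x_0)=0$ and $g(\nabla\psi,\nabla\psi)>0$ at $x_0$. Assume that
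\begin{enumerate}[label=(\roman*)]
\item $g$ is analytic at every point of $\{\psi<0\}$ close to $x_0$;
\item\label{item:convex} $\nabla^2\psi(X,X)<0$ for every zero-energy vector $X$ at $x_0$ with $\mathrm d\psi(X)=0$.
\end{enumerate}
Then $g$ is analytic at $x_0$.
\end{theorem}

\begin{remark}
We do not prove the unconditional rigidity conjecture. Theorem \ref{thm:main} shows that a counterexample satisfying \ref{H1}--\ref{H3} must contain a ray that is trapped in both time directions.
\end{remark}

\subsection{Context}

Hawking \cite{HE73} showed that analytic rotating black holes are axisymmetric, and Carter \cite{Car71} and Robinson \cite{Rob75} showed that axisymmetric ones belong to the Kerr family. The global aspects of this argument were completed in \cite{Chr97,CC08}.

In the smooth category, Ionescu and Klainerman \cite{IK09} proved uniqueness assuming a scalar identity on $S_0$. They introduced condition \ref{item:convex} of Theorem \ref{thm:local}, under the name of $T$-conditional pseudoconvexity. Alexakis, Ionescu and Klainerman constructed the second Killing field near $S_0$ \cite{AIK10a}. They then proved rigidity when the Mars--Simon tensor is small \cite{AIK10b} and when the angular momentum on the horizon is small \cite{AIK14}. To our knowledge, these perturbative theorems are the closest earlier results to Theorem \ref{thm:main}. Carleman estimates extend Killing fields across pseudoconvex hypersurfaces \cite{AIK10b,IK13}, and local extension can fail without pseudoconvexity \cite{IK13}. The difficulty in the conjecture is that non-trapping is a condition in phase space, and does not come with a family of pseudoconvex hypersurfaces.

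Our analytic method comes from the work of J\'ez\'equel and Wang \cite{JW26} on internal waves; see also \cite[Appendix B]{GZ22}. They deform a real domain into complex space, along a vector field adapted to the dynamics of the characteristics, so that a hyperbolic stationary operator becomes elliptic. We use this idea for a quasilinear system whose coefficients are not known to be analytic. Propagation of analyticity for nonlinear equations goes back to Alinhac and M\'etivier \cite{AM84a,AM84b}. For linear waves on Kerr backgrounds, analyticity across the ergoregion is studied in \cite{PV23}.

Our global argument is modelled on Hartogs' continuity principle. It was also prompted by the fact that, on Riemannian surfaces, non-trapping leads to convex foliations \cite{BGL02}, although we do not use that result.

\subsection{Strategy of proof}

For Theorem \ref{thm:local}, let $y\in[0,\delta]$ be the distance to a hypersurface lying just on the analytic side, and consider the deformation $y\mapsto y+\tau(\delta-y)$. Condition \ref{item:convex} says that the wave operator on $T$-invariant functions becomes elliptic when $\tau$ is small and imaginary. We cannot restrict $g$ to the deformed domain, since this is what we want to prove. Instead we expand everything in powers of $\tau$. Ellipticity bounds each Taylor coefficient in terms of the preceding ones, and the series converges.

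For Theorem \ref{thm:main}, we use that the metric is analytic and axisymmetric in a collar of the horizon. By non-trapping, each ray starts and ends in this collar. Rotating its initial part produces a circle of rays, which sweeps out a cylinder. If this cylinder lies in the analytic region, then the rotation field extends along it. The vacuum equations then force the cylinder to be ruled by a \emph{second} family of rays.

A doubly ruled cylinder is a borderline case for condition \ref{item:convex}, and slightly flared copies of it satisfy that condition strictly. Theorem \ref{thm:local} therefore gives an analytic neighbourhood of the cylinder whose width is bounded below. It follows that lying in the analytic region is both an open and a closed property of cylinders, and a connectedness argument covers the ergoregion. Cylinders that fold on the boundary of the ergoregion need a separate barrier.

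\subsection{Structure of the paper}

The geometry of rays and of their cylinders is described in \S\ref{sec:geometry}. Theorem \ref{thm:local} is proved in \S\ref{sec:deformation}, which does not use the black hole assumptions. The continuity argument and the proof of Theorem \ref{thm:main} occupy \S\ref{sec:global}. Appendix \ref{app} contains a classical lemma on separate analyticity.

\section{Geometric and dynamical considerations}\label{sec:geometry}

In this section $(M,g,T)$ is as in Theorem \ref{thm:main}. We recall known facts in \S\ref{sub:general} and \S\ref{sub:collar}, and draw the first consequences of non-trapping in \S\ref{sub:rays}. The main result is Lemma \ref{lem:cylinder}, which describes limits of cylinders of rays.

\subsection{Generalities}\label{sub:general}

The word \emph{invariant} always refers to the flow of $T$. We fix an invariant Riemannian metric on $E$, and \emph{unit} vectors are measured with it. For a function $u$ and a vector $X$, we write
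\[
\dot u=\mathrm du(X),\qquad \ddot u=\nabla^2u(X,X).
\]
These are the first two derivatives of $u$ along the geodesic with velocity $X$. Put $f=g(T,T)$. Zero-energy vectors exist exactly where $f\geq0$, and they are multiples of $T$ where $f=0$. By \ref{H1}, we have $f<0$ for large $|x|$.

Let $\cA\subseteq E$ be the open invariant set where $g$ is analytic, and let $\cN=E\setminus\cA$. Isometries between analytic metrics are analytic, so $\cA$ is an analytic manifold. Killing fields are analytic on it. By a theorem of M\"uller zum Hagen \cite{MzH70}, a vacuum metric is analytic wherever some local Killing field is timelike. In particular $\cN\subseteq\{f\geq0\}$.

A Killing field $Z$ and its derivative $A=\nabla Z$ satisfy the linear transport equations
\begin{equation}\label{eq:transport}
\nabla_XZ=AX,\qquad \nabla_XA=\operatorname{Riem}(X,Z).
\end{equation}
These equations can be solved along any smooth path in $E$. By Nomizu's theorem (\cite{Nom60}; see \cite{Chr97} for indefinite metrics), a germ of Killing field can be continued along any path in $\cA$, and the result depends only on the homotopy class of the path in $\cA$.

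Suppose that $Z$ is a Killing field commuting with $T$. In vacuum, the four-forms
\begin{equation}\label{eq:twist}
T^\flat\wedge Z^\flat\wedge\mathrm dT^\flat,\qquad T^\flat\wedge Z^\flat\wedge\mathrm dZ^\flat
\end{equation}
are constant multiples of the volume form \cite[\S7.1]{Wal84}. Assume that they vanish and that $\Pi=\operatorname{span}(T,Z)$ is a plane. Then, for $B=\nabla T$ and for $B=A$,
\begin{equation}\label{eq:circular}
g(BX,X')=0\quad\text{if }X,X'\in\Pi\text{ or if }X,X'\in\Pi^\perp .
\end{equation}
The first case follows from $[T,Z]=0$ and the Killing equation. The second is the vanishing of \eqref{eq:twist}.

The plane $\Pi$ is timelike exactly when
\[
W=g(T,Z)^2-g(T,T)g(Z,Z)
\]
is positive. In that case $\Pi^\perp$ is spacelike and integrable. Locally $g$ is then the sum of a Riemannian metric on the two-dimensional space of orbits and of a metric on the orbits, and the leaves of $\Pi^\perp$ are totally geodesic. If $c$ is a ray and $J=g(c',Z)$, which is constant, then the velocity $e$ of its projection to a leaf satisfies
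\begin{equation}\label{eq:newton}
\nabla_ee=\tfrac12\nabla V,\qquad g(e,e)=V,\qquad V=J^2f/W.
\end{equation}
Indeed, the reduced Hamiltonian is $\frac12(g(e,e)-V)$.

\subsection{A collar of the horizon}\label{sub:collar}

We use the main results of \cite{AIK10a}. In a neighbourhood of $S_0$ there are non-trivial Killing fields $K$ and $Z$ commuting with $T$, such that $K=0$ on $S_0$, the flow of $Z$ is $2\pi$-periodic, and
\[
T=K+\Omega Z
\]
for a constant $\Omega\neq0$. (The coefficient of $K$ can be normalized to $1$ because $T$ has no closed orbit in $E$.) Since $T$ and $Z$ are parallel on $S_0$, the forms \eqref{eq:twist} vanish.

On $S_0$, the endomorphism $\nabla K$ is a non-zero infinitesimal boost of the normal plane. Denoting by $X^\perp$ the component of $X$ normal to $S_0$, we thus have
\begin{equation}\label{eq:boost}
g(\nabla_XK,\nabla_YK)=-\kappa^2g(X^\perp,Y^\perp),\qquad\kappa\neq0 .
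\end{equation}
Set $\varrho=-g(K,K)$. On $\Sigma$ we get $\varrho=\kappa^2d^2+O(d^3)$, where $d$ is the distance to $S_0$.

For small $\epsilon_0>0$, let the \emph{collar} $\cC\subseteq E$ be the union of the orbits of $T$ through the points of $\Sigma$ near $S_0$ where $\varrho<\epsilon_0$. We extend $K$, $Z$ and $\varrho$ invariantly to $\cC$, and put $\varrho=\epsilon_0$ on $E\setminus\cC$. Since $K$ is timelike on $\cC$, we have $\cC\subseteq\cA$. The field $Z$ preserves $\varrho$, so its flow $R_\phi$ is complete on $\cC$. The isometry $R_{2\pi}$ is the identity near the points of $\Sigma$ close to $S_0$, hence on the connected set $\cC$.

\begin{lemma}\label{lem:collar}
If $\epsilon_0$ is small enough, then every non-zero null vector over $\cC$ with $\dot\varrho=0$ satisfies $\ddot\varrho<0$.
\end{lemma}

\begin{proof}
Otherwise, by invariance, there are points $x_j\in\Sigma$ tending to some $x\in S_0$ and null vectors $X_j$ at $x_j$ with $\dot\varrho=0$ and $\ddot\varrho\geq0$. After rescaling and extraction, $X_j\to X\neq0$. Let $\mathbf n$ be the unit normal to $S_0$ in $\Sigma^0$ at $x$, pointing into $\Sigma$. Then $K(x_j)/d(x_j)\to\nabla_{\mathbf n}K$. Since $\dot\varrho=-2g(K,\nabla_{X_j}K)$, formula \eqref{eq:boost} gives $g(\mathbf n,X)=0$. As $X$ is null, $X^\perp$ is non-zero, and therefore timelike. But then
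\[
\ddot\varrho\longrightarrow-2g(\nabla_XK,\nabla_XK)=2\kappa^2g(X^\perp,X^\perp)<0,
\]
a contradiction.
\end{proof}

\subsection{Consequences of non-trapping}\label{sub:rays}

\begin{lemma}\label{lem:ergosurface}
At every point of $E$ where $f=0$, we have $g(\nabla f,\nabla f)>0$, and $\ddot f>0$ for all zero-energy vectors.
\end{lemma}

\begin{proof}
The vector $\nabla f=-2\nabla_TT$ is orthogonal to the null vector $T$. If it were a multiple of $T$, the orbit of $T$ would be a trapped ray up to parametrization. Hence $g(\nabla f,\nabla f)>0$. For $X=T$, equation \eqref{eq:transport} gives $\ddot f=2g(\nabla_TT,\nabla_TT)>0$.
\end{proof}

\begin{lemma}\label{lem:exit}
Let $c$ be a ray and $0<\epsilon<\sup\varrho\circ c$. Then $\{s:\varrho(c(s))\geq\epsilon\}$ is a compact interval, and $\dot\varrho\neq0$ at its endpoints.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:collar}, the function $\varrho\circ c$ has no local minimum with value less than $\epsilon_0$. So the set in question is an interval. A critical point at level $\epsilon$ would be a strict local maximum. There would then be a local minimum below $\epsilon$ between it and a point where $\varrho>\epsilon$, which is impossible.

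If the interval were not compact, half of $c$ would project into the compact set $\Sigma\cap\{\varrho\geq\epsilon,\ f\geq0\}$. Parametrized by arclength for the auxiliary metric, rays define a flow on the space of unit zero-energy vectors modulo $T$. Our half-ray would have a non-empty compact limit set for this flow, and any orbit in that set would be a trapped ray.
\end{proof}

We call the two endpoints the \emph{entry} and \emph{exit} times at level $\epsilon$. By transversality, they depend smoothly on the ray. Before entry and after exit, the ray lies in $\cC$.

\subsection{Cylinders of rays}

For a ray $c$ and $\phi\in\R/2\pi\mathbb Z$, let $c^\phi$ be the ray that coincides with $R_\phi\circ c$ on the initial part of $c$ contained in $\cC$. If $\epsilon<\sup\varrho\circ c$, then also $\epsilon<\sup\varrho\circ c^\phi$.

\begin{definition}\label{def:symmetric}
A ray $c$ is \emph{symmetric} if, for every $\phi$:
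\begin{enumerate}[label=(\alph*)]
\item\label{sym:a} $c^\phi$ is contained in $\cA$;
\item\label{sym:b} the solution of \eqref{eq:transport} along $c^\phi$ that equals $(Z,\nabla Z)$ before entry also equals $(Z,\nabla Z)$ after exit.
\end{enumerate}
\end{definition}

Rays contained in $\cC$ are symmetric. Convergence of rays will mean convergence of their velocities at one parameter.

\begin{lemma}\label{lem:open}
The set of symmetric rays is open.
\end{lemma}

\begin{proof}
Between entry and exit, the rays $c^\phi$ form a compact family of arcs in $\cA$. The corresponding arcs for a nearby ray also lie in $\cA$. They are homotopic to the former ones in $\cA$, with endpoints moving in $\cC$. Hence \ref{sym:b} persists, by Nomizu's theorem.
\end{proof}

We call an invariant timelike immersed hypersurface \emph{ruled} if its second fundamental form satisfies $\mathrm{II}(X,X)=0$ for every zero-energy vector $X$ tangent to it.

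\begin{lemma}\label{lem:cylinder}
Let $c$ be a limit of symmetric rays (for instance, a symmetric ray). Fix a level $0<\epsilon<\sup\varrho\circ c$, take the entry time to be $0$, and put $\Theta(s,\phi)=c^\phi(s)$. Then the exit time $\ell$ of $c^\phi$ and the function $f\circ\Theta$ do not depend on $\phi$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item\label{cyl:regular} On a subinterval of $[0,\ell]$ where $f>0$, the map $(t,s,\phi)\mapsto\Phi_t\Theta(s,\phi)$ is a ruled immersion. The form $\mathrm ds$ does not vanish on any zero-energy vector tangent to it.
\item\label{cyl:fold} If $f=0$ at $s_*\in(0,\ell)$, there is a ruled immersion $(t,u,\phi)\mapsto\Phi_t\widehat\Theta(u,\phi)$, defined for small $|u|$, such that $\partial_u\widehat\Theta(0,\phi)$ is a positive multiple of $\nabla f$. For $s$ near $s_*$, the circles $\Theta(s,\cdot)$ and $\widehat\Theta((s-s_*)^2,\cdot)$ have the same projection to $\Sigma$.
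\end{enumerate}
\end{lemma}

\begin{proof}
Define $(Z,A)$ along $\Theta$ by solving \eqref{eq:transport} along each $c^\phi$ from $s=0$, and extend these data invariantly to $\Phi_t\Theta$.

Suppose first that $c$ is symmetric. Then $(Z,A)$ is the one-jet of the analytic continuation of the rotation field. This continuation commutes with $T$, and the forms \eqref{eq:twist} vanish for it. Both $Z$ and $\partial_\phi\Theta$ are Jacobi fields along $c^\phi$, and they agree near $s=0$, so
\[
\partial_\phi\Theta=Z.
\]
By \ref{sym:b}, this vector is tangent to $\{\varrho=\epsilon\}$ at the exit. The exit time is therefore independent of $\phi$. So is the Gram matrix of $(T,Z)$, and \eqref{eq:transport} holds in all three directions $t,s,\phi$.

In general, $\Theta$, $Z$, $A$ and the exit times are $C^\infty$ limits of the same objects for symmetric rays, so these identities persist. The number $J=g(\partial_s\Theta,Z)$ is constant. It is non-zero because $K=T-\Omega Z$ is timelike at $s=0$. Since $g(\partial_s\Theta,T)=0$, the vectors $T$ and $Z$ span a plane $\Pi$ everywhere, and \eqref{eq:circular} also passes to the limit.

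We claim that $W>0$ on $[0,\ell]$. This holds at $s=0$, where $K\in\Pi$. If $W(s_1)=0$, then $\Pi\cap\Pi^\perp$ is spanned at $s=s_1$ by a null vector $Y=\mu_1T+\mu_2Z$, with $\mu_1,\mu_2$ independent of $\phi$. The curve
\[
r\longmapsto\Phi_{\mu_1r}\Theta(s_1,\mu_2r),\qquad r\in\R,
\]
has velocity $Y$ and acceleration $(\mu_1\nabla T+\mu_2A)Y$. By \eqref{eq:circular}, the acceleration is orthogonal to both $\Pi$ and $\Pi^\perp$, so it is a multiple of $Y$. Up to parametrization this curve is a ray, and it projects into the projection of the circle $\Theta(s_1,\cdot)$. It is thus trapped, and this contradiction proves the claim.

We may now write
\[
\partial_s\Theta=e+\alpha(s)T+\beta(s)Z,\qquad e\in\Pi^\perp,\qquad g(e,e)=J^2f/W .
\]
Where $f>0$, the vectors $e,T,Z$ are independent and span a timelike space. That space contains exactly two zero-energy lines, spanned by $X_\pm=\pm e+\alpha T+\beta Z$, and $\mathrm ds(X_\pm)=\pm1$. The normal lies in $\Pi^\perp$, so \eqref{eq:circular} gives $\mathrm{II}(e,T)=\mathrm{II}(e,Z)=0$. Hence $\mathrm{II}(X_-,X_-)=\mathrm{II}(X_+,X_+)$. The right-hand side vanishes because $c^\phi$ is a geodesic. This proves \ref{cyl:regular}.

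For \ref{cyl:fold}, remove the motion along the orbits by setting
\[
\Xi(s,\phi)=\Phi_{-\int_0^s\alpha}\,\Theta\Big(s,\phi-\int_0^s\beta\Big).
\]
For fixed $\phi$, the quadruple $(\Xi,\partial_s\Xi,Z,A)$ solves the system of ordinary differential equations made of \eqref{eq:transport} and the first equation in \eqref{eq:newton}. Here $\nabla V$ is regarded as an algebraic expression in $T,\nabla T,Z,A$, smooth where $W>0$. This holds for symmetric rays by \S\ref{sub:general}, and for $c$ by passing to the limit.

The system is reversible, and $\partial_s\Xi=0$ at $s_*$. By uniqueness, $\Xi$ is even in $s-s_*$. Whitney's theorem on even functions gives $\Xi(s,\phi)=\widehat\Theta((s-s_*)^2,\phi)$ with $\widehat\Theta$ smooth near $u=0$, and
\[
\partial_u\widehat\Theta(0,\phi)=\tfrac14\nabla V=\frac{J^2}{4W}\nabla f .
\]
This is a non-zero vector of $\Pi^\perp$, by Lemma \ref{lem:ergosurface} and \eqref{eq:circular}. We thus obtain a timelike immersion for small $|u|$, on which $f$ has the sign of $u$. It is ruled for $u>0$ by \ref{cyl:regular}. For $u<0$ there is nothing to check. At $u=0$ we have $\mathrm{II}(T,T)=0$, since $\nabla_TT=-\frac12\nabla f$ is tangent.
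\end{proof}

\section{Analyticity by complex deformation}\label{sec:deformation}

We prove Theorem \ref{thm:local} in this section. Near an invariant timelike hypersurface with coordinates $(t,x_1,x_2)$ and $T=\partial_t$, the normal exponential map gives Gaussian coordinates in which
\begin{equation}\label{eq:gauss}
g=\mathrm dy^2+\gamma(y,x).
\end{equation}
Here $\gamma$ is a Lorentzian metric in the variables $(t,x_1,x_2)$, with coefficients independent of $t$. Let $a=(\gamma^{ij})_{1\leq i,j\leq2}$ be the block of $\gamma^{-1}$ corresponding to $x_1,x_2$. A zero-energy vector $X$ satisfies $X^\flat=\dot y\,\mathrm dy+\xi\cdot\mathrm dx$, with
\begin{equation}\label{eq:ydot}
\dot y^2+a(\xi,\xi)=0,\qquad \ddot y=-\tfrac12\partial_ya(\xi,\xi).
\end{equation}
The main step is the following statement.

\begin{proposition}\label{prop:box}
Let $D\subseteq\R^2$ be a closed disc, $0<\delta\leq1$ and $Q=[0,\delta]\times D$. Let \eqref{eq:gauss} be a vacuum metric with $\gamma$ smooth near $Q$. Assume that
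\begin{enumerate}[label=(\roman*)]
\item\label{box:positive} for some $b\in\R$ with $|b|\delta\leq1$, the matrix $\partial_ya+ba$ is positive definite on $Q$;
\item\label{box:known} $\gamma$ is real-analytic near $(\{0\}\times D)\cup([0,\delta]\times\partial D)$.
\end{enumerate}
Then $\gamma$ is real-analytic in the interior of $Q$.
\end{proposition}

Nothing is assumed on the face $y=\delta$. We rewrite the vacuum equations in \S\ref{sub:system}, prove the elliptic estimate in \S\ref{sub:elliptic}, and sum the Taylor series in \S\ref{sub:sum}. Throughout, $H^s=H^s(D)$ and $L^2H^s=L^2((0,\delta);H^s)$. Constants may depend on $\gamma$, but never on the integer $n$.

\subsection{The vacuum equations in Gaussian coordinates}\label{sub:system}

Put $k=\frac12\partial_y\gamma$ and $\theta=\operatorname{tr}_\gamma k$. Let $v$ be the list of the components of $\gamma$, $\gamma^{-1}$ and $\theta$, and let $U=(v,k)$. Define the scalar operators
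\[
P=\partial_y^2+\partial_ia^{ij}\partial_j,\qquad P'=\partial_i(\partial_ya^{ij})\partial_j .
\]
It is well known that $k$ solves a wave equation in such a gauge; see for instance \cite{FL23} for the case of a timelike normal.

\begin{lemma}\label{lem:system}
We have
\begin{equation}\label{eq:system}
\partial_yv=G(U),\qquad Pk=F,
\end{equation}
where $G$ is a polynomial and $F$ is a finite sum of terms $\mathcal B(U,\dots,U,v)$. Each $\mathcal B$ is a bounded multilinear map $H^2\times\dots\times H^2\times H^3\to H^1$, independent of $y$.
\end{lemma}

\begin{proof}
Let $\overline\nabla$ be the connection of $\gamma$. The vacuum equations read
\begin{gather*}
\partial_y\theta=-k^{\mu\nu}k_{\mu\nu},\qquad \overline\nabla^\nu k_{\mu\nu}=\partial_\mu\theta,\\
\partial_yk_{\mu\nu}=\Ric(\gamma)_{\mu\nu}+2k_{\mu\sigma}k^\sigma_\nu-\theta k_{\mu\nu}.
\end{gather*}
The first one, together with $\partial_y\gamma=2k$ and $\partial_y\gamma^{-1}=-2\gamma^{-1}k\gamma^{-1}$, gives the equation for $v$. The variation formula for the Ricci tensor and the second equation give
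\begin{align*}
\partial_y\Ric(\gamma)_{\mu\nu}&=\overline\nabla^\sigma\overline\nabla_\mu k_{\nu\sigma}+\overline\nabla^\sigma\overline\nabla_\nu k_{\mu\sigma}-\overline\nabla^\sigma\overline\nabla_\sigma k_{\mu\nu}-\overline\nabla_\mu\overline\nabla_\nu\theta\\
&=-\overline\nabla^\sigma\overline\nabla_\sigma k_{\mu\nu}+\overline\nabla_\mu\overline\nabla_\nu\theta+(\operatorname{Riem}(\gamma)*k)_{\mu\nu},
\end{align*}
where $*$ denotes contractions.

Differentiate the third equation in $y$, and use that equation again to eliminate $\partial_yk$ from the right-hand side. This yields $Pk=F$, where $F$ is a sum of monomials $q(U)\,\partial_x^\alpha U\,\partial_x^\beta v$ with $|\alpha|\leq1$ and $|\alpha|+|\beta|\leq2$. In dimension two, multiplication is bounded from $H^2\times H^2$ to $H^2$ and from $H^2\times H^1$ to $H^1$. The mapping property follows.
\end{proof}

\subsection{Ellipticity on the deformed domain}\label{sub:elliptic}

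Set $\chi=\delta-y$. We deform $Q$ along the vector field $\chi\partial_y$:
\[
Q_\tau=\{(y+\tau\chi,x):(y,x)\in Q\},\qquad\tau\in\mathbb C .
\]
The face $y=\delta$, on which we have no information, does not move. For a function $h$ on $Q$, write $h_n=\partial_y^nh/n!$. The formal restriction of $h$ to $Q_\tau$ is the series $\sum_n\tau^n\chi^nh_n$.

Up to sign, the formal principal symbol of $P$ on $Q_\tau$ is
\[
p^{(\tau)}=(1-\tau)^{-2}\eta^2+a(y+\tau\chi,x)(\xi,\xi),
\]
and therefore
\begin{equation}\label{eq:symbol}
(1+\tau b\chi)p^{(\tau)}=p^{(0)}+\tau\Big((2+b\chi)\eta^2+\chi(\partial_ya+ba)(\xi,\xi)\Big)+O(\tau^2).
\end{equation}
By \ref{box:positive}, the coefficient of $\tau$ is positive definite for $y<\delta$. For small imaginary $\tau\neq0$, this is ellipticity of the kind found in \cite[Lemma 3.1]{JW26}. The next lemma is the corresponding estimate for the coefficient of $\tau^n$.

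\begin{lemma}\label{lem:elliptic}
There is $C$ such that, for all large $n$ and all smooth real functions $w$ on $Q$ vanishing near $[0,\delta]\times\partial D$,
\begin{multline}\label{eq:elliptic}
\n{\chi^n\partial_yw}_{L^2H^2}+\n{\chi^{n+\frac12}w}_{L^2H^3}\\
\leq C\n{\chi^{n-\frac12}Pw}_{L^2H^1}+C\n{\chi^{n+\frac12}\Big(\frac{P\partial_yw}{n+1}+P'w\Big)}_{L^2H^1}\\
+Cn\n{\chi^{n-1}w}_{L^2H^2}+Cn\sum_{j\leq2}\n{\partial_y^jw(0,\cdot)}_{H^3}.
\end{multline}
\end{lemma}

\begin{proof}
Denote the left-hand side by $\mathcal E$. Denote by $\mathcal S$ and $\mathcal L$ the second and third lines, with $C=1$. Let $z=\partial_x^\alpha w$ with $|\alpha|\leq2$, and $\lambda=\frac{2n+1}{2n+2}$. We abbreviate $a(\nabla_xz,\nabla_xz)$ to $a[z]$.

For a weight $\mu(y)$ we have, up to boundary terms,
\[
\int\mu z\,\partial_y^3z=\frac32\int\mu'|\partial_yz|^2-\frac12\int\mu'''z^2 .
\]
Using this formula and $2a(\nabla_x\partial_yz,\nabla_xz)=\partial_y(a[z])-(\partial_ya)[z]$, we integrate by parts on $Q$ and find
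\begin{align*}
I_1&:=-\int\chi^{2n+1}z\Big(\frac{P\partial_yz}{n+1}+P'z\Big)\\
&\phantom{:}=\lambda\int\chi^{2n}\Big(3|\partial_yz|^2+a[z]+\chi(\partial_ya)[z]\Big)+O(\mathcal L^2),\\
I_2&:=\int\chi^{2n}(1-b\chi)\,z\,Pz\\
&\phantom{:}=-\int\chi^{2n}(1-b\chi)\Big(|\partial_yz|^2+a[z]\Big)+O(\mathcal L^2).
\end{align*}
The boundary terms vanish at $y=\delta$ and are $O(\mathcal L^2)$ at $y=0$. Hence
\begin{equation}\label{eq:identity}
I_1+\lambda I_2=\lambda\int\chi^{2n}\Big((2+b\chi)|\partial_yz|^2+\chi(\partial_ya+ba)[z]\Big)+O(\mathcal L^2).
\end{equation}
This is the quadratic form that appears in \eqref{eq:symbol}. Its sum over $\alpha$ is at least $C^{-1}\mathcal E^2-C\mathcal L^2$.

To bound $I_1$ and $I_2$ from above, commute $\partial_x^\alpha$ with $P$ and $P'$. Each commutator is a divergence in $x$ of an operator of order at most two in $x$. For fixed $y$ and smooth $h$, one integration by parts thus gives
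\[
\Big|\int_Dz\,\partial_x^\alpha h\Big|\leq C\n w_{H^3}\n h_{H^1},\qquad
\Big|\int_Dz\,[P,\partial_x^\alpha]h\Big|\leq C\n w_{H^3}\n h_{H^2},
\]
and likewise for $P'$. The commutators applied to $w$ contribute $O(\mathcal E\mathcal L)$. The one applied to $\partial_yw/(n+1)$ contributes $O(\mathcal E^2/n)$. Therefore
\[
|I_1|+|I_2|\leq C\mathcal E(\mathcal S+\mathcal L+\mathcal E/n).
\]
Together with \eqref{eq:identity}, this gives \eqref{eq:elliptic} for large $n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:box}}\label{sub:sum}

For a smooth function $h$ on $Q$, put
\[
N_n(h)=\sup_y\chi^n\n{h_n}_{H^2}+\n{\chi^n\partial_yh_n}_{L^2H^2}+\n{\chi^{n+\frac12}h_n}_{L^2H^3}.
\]
The space $H^2$ is an algebra, and $\n{hh'}_{H^3}\leq C(\n h_{H^2}\n{h'}_{H^3}+\n h_{H^3}\n{h'}_{H^2})$. The Leibniz rule therefore gives
\begin{equation}\label{eq:product}
N_n(hh')\leq C\sum_{j=0}^nN_j(h)N_{n-j}(h').
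\end{equation}
Let $M_0=1+N_0(U)$ and $M_n=N_n(U)$ for $n\geq1$. These numbers are finite because $U$ is smooth. Fix an integer $d$ larger than the sum of the degrees of $F$ and $G$, and define
\[
S_n=\sum_{j_1+\dots+j_d=n}M_{j_1}\cdots M_{j_d},\qquad S_n^*=S_n-dM_0^{d-1}M_n\quad(n\geq1).
\]
Thus $S_n^*$ collects the products in which all indices are less than $n$. Writing $G$ for the function $G(U)$, we have $N_n(G)\leq CS_n$ by \eqref{eq:product}.

\begin{lemma}\label{lem:source}
For $n\geq2$,
\begin{multline*}
\n{\chi^{n-\frac12}Pk_n}_{L^2H^1}+\n{\chi^{n+\frac12}(Pk_{n+1}+P'k_n)}_{L^2H^1}\\
\leq C\Big(S_n^*+S_{n-1}+\frac{S_n}n\Big).
\end{multline*}
\end{lemma}

\begin{proof}
The $m$-th Taylor coefficient of $Pk=F$ is
\begin{equation}\label{eq:order}
Pk_m=F_m-\sum_{l=1}^m\partial_i\big(a^{ij}_l\partial_jk_{m-l}\big).
\end{equation}
The term $l=1$ of the sum is $P'k_{m-1}$. The entries of $a$ are components of $v$, and $v_l=G_{l-1}/l$ for $l\geq1$. Hence
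\begin{equation}\label{eq:b1}
\n{\chi^{m-\frac12}\partial_i(a_l^{ij}\partial_jk_{m-l})}_{L^2H^1}\leq\frac ClN_{l-1}(G)M_{m-l}.
\end{equation}
Each term $\mathcal B$ of $F$ contributes to $F_m$ the sum over $0\leq l\leq m$ of
\[
F_{m,l}=\sum_{j_1+\dots+j_r=m-l}\mathcal B(U_{j_1},\dots,U_{j_r},v_l).
\]
For $l\geq1$ we get in the same way
\begin{equation}\label{eq:b2}
\n{\chi^{m-\frac12}F_{m,l}}_{L^2H^1}\leq\frac ClN_{l-1}(G)\sum_{j_1+\dots+j_r=m-l}M_{j_1}\cdots M_{j_r}.
\end{equation}
For $l\in\{0,1\}$ there is a second bound. The function $v_l$ is bounded in $H^3$, and $jU_j=\partial_yU_{j-1}$. Multiplying $F_{m,l}$ by $m-l=j_1+\dots+j_r$ and using $\chi\leq1$, we obtain
\begin{equation}\label{eq:b3}
\n{\chi^{m-\frac12}F_{m,l}}_{L^2H^1}\leq\frac C{m-l}S_{m-l-1}.
\end{equation}

For $m=n$, we use \eqref{eq:b3} for $l=0$ and \eqref{eq:b1}, \eqref{eq:b2} for $l\geq1$. After $N_{l-1}(G)$ is expanded by \eqref{eq:product}, all products have total index $n-1$. Their sum is at most $CS_{n-1}$.

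For $m=n+1$, we move the term $l=1$ of the sum in \eqref{eq:order} to the left. By \eqref{eq:b3}, the terms $F_{m,0}$ and $F_{m,1}$ contribute $C(S_n/n+S_{n-1})$. The terms with $l=n+1$ contribute $CS_n/n$. For $2\leq l\leq n$, the products in \eqref{eq:b1} and \eqref{eq:b2} have total index $n$ and all indices less than $n$. They contribute $CS_n^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Choose a smooth function $\zeta(x)$, compactly supported in the interior of $D$, such that $U$ is analytic near $[0,\delta]\times(D\cap\operatorname{supp}(1-\zeta))$. On this set and on $\{y=0\}$, the Cauchy estimates bound $U_n$ and any fixed number of its derivatives by $C^{n+1}$.

Apply Lemma \ref{lem:elliptic} to the components of $w=\zeta k_n$, noting that $\partial_yk_n=(n+1)k_{n+1}$. The commutators with $\zeta$, the boundary terms and the norms of $(1-\zeta)k_n$ are all $O(C^n)$. Also,
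\[
n\n{\chi^{n-1}k_n}_{L^2H^2}=\n{\chi^{n-1}\partial_yk_{n-1}}_{L^2H^2}\leq M_{n-1}.
\]
With Lemma \ref{lem:source}, this bounds the last two terms of $N_n(k)$. The last two terms of $N_n(v)$ are at most $N_{n-1}(G)\leq CS_{n-1}$, because $v_n=G_{n-1}/n$. Finally, $\chi^nU_n$ vanishes at $y=\delta$ and
\[
\partial_y(\chi^nU_n)=\chi^n\partial_yU_n-\chi^{n-1}\partial_yU_{n-1},
\]
which controls the first term of $N_n(U)$. For large $n$ we have obtained
\[
M_n\leq C(S_n^*+S_{n-1}+S_n/n)+C^n .
\]
The multiple of $M_n/n$ contained in $S_n/n$ can be absorbed. After enlarging $C$ to cover the remaining values of $n$, we get
\begin{equation}\label{eq:recursion}
M_n\leq C(S_n^*+S_{n-1})+C^n\qquad\text{for all }n\geq1 .
\end{equation}

By the implicit function theorem, the equation
\begin{multline*}
m=C\big((M_0+m)^d-M_0^d-dM_0^{d-1}m\big)\\
+C\tau(M_0+m)^d+\frac{C\tau}{1-C\tau}
\end{multline*}
has a holomorphic solution $m(\tau)=\sum_{n\geq1}m_n\tau^n$ near $0$. Its coefficients satisfy \eqref{eq:recursion} with equality. Hence $M_n\leq m_n$ by induction, and $M_n$ grows at most exponentially.

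Since $H^2\subseteq L^\infty$, it follows that $|\partial_y^nU|\leq C^{n+1}n!\,\chi^{-n}$. For each $\delta'<\delta$, the function $U(\cdot,x)$ therefore extends holomorphically to a fixed complex neighbourhood of $[0,\delta']$, with a bound uniform in $x$. As $U$ is jointly analytic near $\{0\}\times D$, Lemma \ref{lem:bernstein}, applied on small squares in $D$, finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Add to $\psi$ the fourth power of the distance to $x_0$, measured in coordinates on the local space of orbits of $T$. The hypotheses are preserved. Moreover, near $x_0$, the metric is now analytic on all of $\{\psi\leq0\}$, except possibly on the orbit of $x_0$.

Take Gaussian coordinates \eqref{eq:gauss} based on $\{\psi=0\}$, with $y$ of the same sign as $\psi$. By \eqref{eq:ydot} and condition \ref{item:convex}, at $x_0$ we have $\partial_ya(\xi,\xi)>0$ whenever $\xi\neq0$ and $a(\xi,\xi)=0$. By Finsler's lemma on pairs of quadratic forms, $\partial_ya+ba$ is then positive definite at $x_0$ for some $b\in\R$.

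Choose a small disc $D$ centred at the $x$-coordinate of $x_0$. Then choose $\delta\in(0,1]$ so small that $|b|\delta\leq1$, that $\partial_ya+ba>0$ on $[-\delta,\delta]\times D$, and that $g$ is analytic at the points over $[-\delta,\delta]\times\partial D$.

The disc $\{t=0,\ y=-\delta/2,\ x\in D\}$ lies in the open set where $g$ is analytic, which is an analytic manifold. We can thus approximate its parametrization, in the $C^\infty$ topology on a neighbourhood of $D$, by an analytic one. Flow the new disc by $T$ and take Gaussian coordinates based on the resulting hypersurface.

If the approximation is good enough, then $x_0$ lies over the interior of the new box $[0,\delta]\times D$, and assumption \ref{box:positive} of Proposition \ref{prop:box} holds. The normal geodesics issued from a neighbourhood of $\partial D$ remain in the analytic region. So the new coordinates are analytic near the bottom and the side of the box, which gives assumption \ref{box:known}. Proposition \ref{prop:box} shows that $g$ is analytic at $x_0$. \qed

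\section{Propagation across the ergoregion}\label{sec:global}

We return to the assumptions of Theorem \ref{thm:main}. The theorem will follow from:

\begin{proposition}\label{prop:all}
Every ray is symmetric.
\end{proposition}

We construct barriers around ruled hypersurfaces in \S\ref{sub:barrier}, use them to prove Proposition \ref{prop:all} in \S\ref{sub:closed}, and conclude in \S\ref{sub:end}. All sets and functions below are invariant, and compactness is meant modulo $T$. For an immersed hypersurface, Gaussian coordinates define only a local diffeomorphism into $E$, and we still write $\cN$ for the preimage of $\cN$. This causes no difficulty, since Theorem \ref{thm:local} is local.

\subsection{Barriers around ruled hypersurfaces}\label{sub:barrier}

\begin{lemma}\label{lem:ruled}
Let $y$ be the Gaussian coordinate of a ruled hypersurface, and assume that $0$ is a regular value of the restriction of $f$ to this hypersurface. Then, near any compact part of it, there is $C_0$ such that
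\begin{equation}\label{eq:ruled}
|\ddot y|\leq C_0(|y|+\dot y^2)
\end{equation}
for all unit zero-energy vectors. The constant and the size of the neighbourhood can be chosen uniformly for nearby ruled hypersurfaces, in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
The form $a$ is the restriction to a plane of a non-degenerate form in three variables, so its rank is at least one. Moreover $\det a=f/\det\gamma$. It follows that $0$ is a regular value of $(x,\xi)\mapsto a(0,x)(\xi,\xi)$ on $\{|\xi|=1\}$. Indeed, at a zero of this function, the derivative in $\xi$ is non-zero if $f\neq0$. If $f=0$, the derivative in $x$ is a non-zero multiple of $\mathrm d_xf$.

By \eqref{eq:ydot}, being ruled means that $\partial_ya(0,x)(\xi,\xi)$ vanishes on this zero set. Hence $|\partial_ya(\xi,\xi)|\leq C|a(\xi,\xi)|$ at $y=0$, and
\[
|\partial_ya(\xi,\xi)|\leq C\big(|a(\xi,\xi)|+|y||\xi|^2\big)
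\]
nearby. We conclude by \eqref{eq:ydot}. All constants are stable under small smooth perturbations.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $\mathcal O$ be a compact region in Gaussian coordinates on which \eqref{eq:ruled} holds. Let $w\geq0$ be continuous on $\mathcal O$ and smooth where it is positive. Let $\varepsilon>0$ and $\mathcal H=\mathcal O\cap\{|y|<\varepsilon w\}$. Assume that
\begin{enumerate}[label=(\roman*)]
\item\label{bar:1} $\cN\cap\mathcal H$ meets neither $\{y=0\}$ nor $\partial\mathcal O$;
\item\label{bar:2} on $\mathcal H$, the vector $\nabla y-\mu\nabla w$ has positive square norm for $|\mu|\leq\varepsilon$;
\item\label{bar:3} on $\mathcal H$, we have $\ddot w>C_0(w+\varepsilon\dot w^2)$ for all unit zero-energy vectors with $|\dot y|\leq\varepsilon|\dot w|$.
\end{enumerate}
Then $\cN\cap\mathcal H=\emptyset$.
\end{lemma}

\begin{proof}
Suppose not. For small $h>0$, the function $(|y|+h)/w$ then has a minimum $\mu\in(0,\varepsilon)$ on $\cN\cap\mathcal O$. It is attained at a point of $\mathcal H$. By \ref{bar:1}, this point is interior to $\mathcal O$ and has $y\neq0$.

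Near that point, $\psi=|y|+h-\mu w$ is smooth and non-negative on $\cN$, and it vanishes at the point. By \ref{bar:2} and Theorem \ref{thm:local}, there must be a unit zero-energy vector with $\dot\psi=0$ and $\ddot\psi\geq0$. Then $|\dot y|=\mu|\dot w|$ and
\[
\mu\ddot w\leq|\ddot y|\leq C_0(\mu w+\mu^2\dot w^2),
\]
which contradicts \ref{bar:3}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:all}}\label{sub:closed}

\begin{lemma}\label{lem:closed}
A limit of symmetric rays is symmetric.
\end{lemma}

\begin{proof}
Let $c_j\to c$ with $c_j$ symmetric. Let $\Theta_j\to\Theta$ be the cylinders of Lemma \ref{lem:cylinder}, for a common level $\epsilon$. Condition \ref{sym:b} of Definition \ref{def:symmetric} passes to the limit, by continuous dependence in \eqref{eq:transport}. Suppose that \ref{sym:a} fails. There is then a first $s_*\in(0,\ell)$ such that the circle $\Theta(s_*,\cdot)$ meets $\cN$.

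\smallskip
\emph{First case: $f>0$ at $s_*$.} Choose $s_0<s_*<s_1$ in $(0,\ell)$ with $f>0$ on $[s_0,s_1]$. For large $j$, the cylinder $\Theta_j$ defines a ruled hypersurface over this interval. In its Gaussian coordinates, take
\[
\mathcal O=\{|y|\leq r,\ s_0\leq s\leq s_1\},\qquad w=e^{\Lambda(s_1-s)}-1 .
\]
Since $\Theta_j\to\Theta$ smoothly, we can choose $r$, $C_0$ and all the constants below independently of $j$.

By Lemma \ref{lem:cylinder}\ref{cyl:regular} and compactness, $|\dot s|$ is bounded below for unit zero-energy vectors with $|y|+|\dot y|$ small. For such vectors, and for $\Lambda$ large,
\[
\ddot w=(\Lambda^2\dot s^2-\Lambda\ddot s)(w+1)\geq(C_0+1)(w+1).
\]
With $\Lambda$ fixed, assumptions \ref{bar:2} and \ref{bar:3} of Lemma \ref{lem:barrier} hold for small $\varepsilon$.

Assumption \ref{bar:1} also holds for small $\varepsilon$. Indeed, $\{y=0\}\subseteq\cA$ because $c_j$ is symmetric. The set $\mathcal H$ avoids $\{s=s_1\}$ and $\{|y|=r\}$. Its part in $\{s=s_0\}$ is close to the compact subset $\Theta(s_0,\cdot)$ of $\cA$.

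Lemma \ref{lem:barrier} now shows that $\cA$ contains a neighbourhood of $\Theta_j(s_*,\cdot)$ of size independent of $j$. Letting $j\to\infty$ gives $\Theta(s_*,\cdot)\subseteq\cA$, a contradiction.

\smallskip
\emph{Second case: $f=0$ at $s_*$.} Use the Gaussian coordinates of the hypersurface given by Lemma \ref{lem:cylinder}\ref{cyl:fold}, to which Lemma \ref{lem:ruled} applies. Along the circle $\Gamma=\{y=u=0\}$, the vectors $\nabla y$ and $\nabla f$ are orthogonal and have positive square norms. Hence $(y,f,\phi)$ are coordinates modulo $T$ near $\Gamma$, and $g$ is positive definite on the span of $\nabla y$ and $\nabla f$ there. Take
\[
\mathcal O=\{|y|\leq r,\ 0\leq f\leq f_0\},\qquad w=\sigma+f,\qquad\sigma=\sqrt f .
\]
Assumption \ref{bar:2} holds if $r$ and $f_0$ are small.

To check \ref{bar:3}, consider the ray with unit velocity $X$ at a point where $f>0$. Along it, $T$ is a Jacobi field orthogonal to the velocity. Its class $\overline T$ in the Euclidean plane $(\R X)^\perp/\R X$ has length $\sigma$. By the Jacobi equation, $|\overline T''|\leq C\sigma$ at our point, uniformly on $\mathcal O$. Therefore
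\[
|\dot\sigma|\leq|\overline T'|\leq C,\qquad
\ddot\sigma=\frac{|\overline T'|^2-\dot\sigma^2+g(\overline T,\overline T'')}\sigma\geq-C\sigma .
\]
By Lemma \ref{lem:ergosurface} and compactness, $\ddot f\geq c_0>0$ near $\Gamma$. So $\dot w$ is bounded and $\ddot w\geq c_0-C\sigma$. This gives \ref{bar:3}, if we choose first $f_0$ and then $\varepsilon$ small enough.

The set $\{y=0,\ 0<f\leq f_0\}$ corresponds to circles with $s<s_*$, so it lies in $\cA$. After decreasing $\varepsilon$ once more, \ref{bar:1} holds as in the first case.

Lemma \ref{lem:barrier} and the inclusion $\cN\subseteq\{f\geq0\}$ show that
\[
\psi=y^2-\varepsilon^2f
\]
is non-negative on $\cN$ near $\Gamma$. On $\Gamma$ we have $\psi=0$, and $\nabla\psi=-\varepsilon^2\nabla f$ has positive square norm. The zero-energy vectors there are multiples of $T$, so $\dot y=0$ and $\ddot\psi=-\varepsilon^2\ddot f<0$. Theorem \ref{thm:local} gives $\Gamma\subseteq\cA$, again a contradiction.
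\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:all}]
Let $c$ be a ray. By Lemmas \ref{lem:ergosurface} and \ref{lem:exit}, it passes through a point $x\in\cC$ where $f>0$. At this point $J=g(c',Z)\neq0$ and $\Pi$ is a timelike plane, because it contains $K$.

The zero-energy vectors $X$ at $x$ with $g(X,Z)=J$ form a circle. Their component in $\Pi$ is fixed, and their component $e\in\Pi^\perp$ is subject only to $g(e,e)=J^2f/W$. Since $\mathrm d\varrho$ vanishes on $\Pi$, one of these vectors has $\dot\varrho=0$. By Lemma \ref{lem:collar}, the function $\varrho$ attains its maximum along the corresponding ray at $x$. That ray stays in $\cC$, so it is symmetric.

By Lemmas \ref{lem:open} and \ref{lem:closed}, the vectors that generate symmetric rays form an open and closed subset of the circle. This subset is not empty, so it contains $c'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:end}

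Every point of $E$ with $f\geq0$ lies on a ray, and thus belongs to $\cA$ by Proposition \ref{prop:all}. Since $\cN\subseteq\{f\geq0\}$, the metric is analytic on all of $E$. By \ref{H2}, the manifold $E$ is simply connected. Nomizu's theorem therefore extends $Z$ from $\cC$ to a Killing field on $E$, which still commutes with $T$.

We check that $Z$ is complete. Its orbits cannot approach the horizon, because $Z$ preserves $\varrho$. In $M^{\rm end}$, the Christoffel symbols are $O(|x|^{-2})$ and the curvature is $O(|x|^{-3})$. Integrating \eqref{eq:transport} along radial lines and using Gronwall's inequality, we get $Z=O(|x|)$. So the orbits cannot reach infinity in finite time either. The projection of $Z$ to $\Sigma$ is thus complete, and so is $Z$, by invariance. Its flow at time $2\pi$ is an isometry equal to the identity on $\cC$, hence on $E$.

It remains to quote the Carter--Robinson theorem \cite{Car71,Rob75}, for which we refer to \cite{CC08} and which is also the final step in \cite{AIK10b}. It states that, if a regular stationary black hole carries on $E$ and near $S_0$ a non-trivial Killing field that commutes with $T$ and has periodic flow, then $E$ is isometric to the exterior of a subextremal Kerr black hole. The field $Z$ has these properties. \qed

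\appendix

\section{A lemma on separate analyticity}\label{app}

The following form of a classical theorem of Bernstein was used in the proof of Proposition \ref{prop:box}.

\begin{lemma}\label{lem:bernstein}
Let $\mathcal W\subseteq\mathbb C$ be a connected open set containing $0$. Let $h$ be bounded and continuous on $\mathcal W\times[-1,1]^2$, and holomorphic in the first variable. Assume that $h$ extends holomorphically to a complex neighbourhood of $\{0\}\times[-1,1]^2$. Then $h$ extends holomorphically to a complex neighbourhood of every point of $\mathcal W\times[-1,1]^2$.
\end{lemma}

\begin{proof}
Expand $h(y,x)=\sum_{\mu\in\mathbb N^2}h^\mu(y)\mathsf T_{\mu_1}(x_1)\mathsf T_{\mu_2}(x_2)$ in Chebyshev polynomials. The $h^\mu(y)$ are the cosine coefficients of $h(y,\cos\vartheta_1,\cos\vartheta_2)$. They are therefore holomorphic and uniformly bounded on $\mathcal W$. The assumption near $y=0$ gives $|h^\mu|\leq Ce^{-c|\mu|}$ on a small disc, for some $c>0$.

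By the two-constants theorem, the same bound holds on any compact subset of $\mathcal W$, with a smaller $c>0$. On a small complex neighbourhood of $[-1,1]$ we have $|\mathsf T_m|\leq e^{cm/2}$ for all $m$. The series thus converges uniformly on a complex neighbourhood of each point.
\end{proof}

\end{document}
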